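\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cZ}{\mathcal Z}
\newcommand{\om}{\omega}\newcommand{\lam}{\lambda}\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Szeg\H{o} constants and the Lyapunov exponent for skew-shift Schr\"odinger cocycles at arbitrary coupling}
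\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study discrete Schr\"odinger operators sampled along the skew-shift orbit $x_n=\binom n2\om+ny+x$. We prove that the potential $2\lam(\cos 2\pi x_n-\eps\cos 2\pi x_{n+1})$ has positive Lyapunov exponent at almost every energy, and hence no absolutely continuous spectrum, for every irrational $\om$, every $\lam>0$ and every $\eps>0$. The same holds for the potential $2\lam\cos2\pi x_n$ once the hopping is modulated by any non-constant positive $C^1$ function of $x_n$. For the unmodified potential $2\lam\cos 2\pi x_n$ we obtain positivity at almost every energy outside $[-2,2]$; the energies inside remain open. The main tool is a subharmonicity inequality, in the variable $y$, for the Szeg\H{o} constant of the matrix function of $x$ formed by the transfer matrices.
\end{abstract}

\section{Introduction and main results}

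A quantum particle on $\Z$ is localized by an independent random potential, however weak. A weak analytic quasi-periodic potential lets it travel. It is natural to ask where, between these extremes, a smooth deterministic potential starts to act like a random one. The skew-shift has long been the test case.

Let $\T=\R/\Z$ and let $\om$ be irrational. The skew-shift is the map $S(x,y)=(x+y,y+\om)$ of $\T^2$. It is minimal and ergodic for Lebesgue measure, and the first coordinate of $S^n(x,y)$ is
\begin{equation}\label{eq:xn}
x_n=x+ny+\theta_n,\qquad \theta_n=\binom n2\om .
\end{equation}
A potential $v_n$ sampled along this orbit defines the Schr\"odinger operator
\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+v_n\psi_n
\]
on $\ell^2(\Z)$. The Lyapunov exponent $L(E)$ is the exponential growth rate of the transfer matrices of $H\psi=E\psi$. By Kotani theory, $H$ has no absolutely continuous spectrum exactly when $L(E)>0$ for Lebesgue almost every $E$.

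If $x_n$ is replaced by a rotation orbit $x+n\alpha$ with $\alpha$ Diophantine, every sufficiently small analytic potential has absolutely continuous spectrum \cite{BJ}. The skew-shift is expected to behave in the opposite way; see \cite[Chapter 15]{B1} and \cite{Dam,HLS}.

\begin{conj}\label{conj}
For $v_n=2\lam\cos 2\pi x_n$, the exponent $L(E)$ is positive for all $\lam>0$ and $E\in\R$.
\end{conj}

Herman's subharmonicity argument \cite{Her} settles $\lam>1$, and localization at large coupling was proved in \cite{BGS}. Much less is known at small coupling. Bourgain \cite{B2,B3} obtained positivity for most energies, and some point spectrum, for special frequencies depending on $\lam$. Kr\"uger \cite{K1} obtained positivity for most energies for skew-shifts on tori of large dimension. Finite-size criteria were developed in \cite{HLS2}. Han, Lemm and Schlag \cite{HLS} used Weyl sums to show that the averaged zero-energy transfer matrices grow as Conjecture \ref{conj} predicts, to second order in $\lam^2$.

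Two results hold at all couplings for other sampling functions. Shi and Wen \cite{SW} proved localization for the unbounded potential $\tan\pi(\theta+n^2\om)$, for almost every $(\theta,\om)$. The closest predecessor of our work is Kr\"uger's theorem \cite{K2} on multiples of $\cos2\pi x_n-\cos2\pi x_{n+1}$. It gives $L(E)>0$ for Diophantine $\om$ and $E$ in a small neighborhood of $0$, through a relation with an exactly solvable CMV matrix.

In this paper we treat almost every energy, with no arithmetic condition on $\om$ and no condition on the coupling. Our contributions are the following.

\begin{itemize}
\item Theorem \ref{thm:1} shows that $L(E)>0$ for almost every $E$ for the potentials
\begin{equation}\label{eq:model}
v_n=2\lam\big(\cos2\pi x_n-\eps\cos2\pi x_{n+1}\big),\qquad \lam>0,\ \eps>0 .
\end{equation}
Kr\"uger's potential is the case $\eps=1$, and the potential of Conjecture \ref{conj} is the limit $\eps\to0$. The cosine may be replaced by any non-constant $C^1$ function. As far as we know, these are the first explicit analytic potentials over the skew-shift of $\T^2$ for which absolutely continuous spectrum is excluded at small coupling for a given frequency, such as the golden mean.
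\item Theorem \ref{thm:2} gives the same conclusion for the potential of Conjecture \ref{conj}, if the hopping is modulated along the orbit, however weakly.
\item Theorem \ref{thm:3} concerns the unmodified model. It proves the assertion of Conjecture \ref{conj} for all $\lam>0$ and almost every $E\notin[-2,2]$.
\end{itemize}

We do not prove Conjecture \ref{conj} itself. For $\eps=0$ our main inequality is exactly borderline in $[-2,2]$; see Section \ref{ssec:disc}. Also, all our results allow an exceptional set of energies of measure zero.

Section 2 states the theorems and the two estimates behind them. The estimates are proved in Sections 3 and 4 and combined in Section 5.

\section{Main results}
\subsection{Setup}

We write $p=(x,y)$, $e(x)=e^{2\pi ix}$, and $\E$ for integration over $\T^2$. The Frobenius norm of a matrix is $|\cdot|$, and $\|\cdot\|_q$ is the norm of $L^q(\T^2)$. Operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_{tr}$.

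All our models are Jacobi operators
\begin{equation}\label{eq:jacobi}
(H_p\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+b_n\psi_n,\qquad a_n=a(S^np),\quad b_n=b(S^np),
\end{equation}
with real $a,b\in C^1(\T^2)$ and $a>0$. The Schr\"odinger case is $a\equiv1$. For $E\in\R$ let
\[
A=\frac1a\mat{E-b}{-1}{a^2}{0},\qquad A_N(p)=A(S^{N-1}p)\cdots A(p).
\]
For a solution of $H_p\psi=E\psi$, the matrix $A(p)\in SL(2,\R)$ maps $(\psi_0,a_{-1}\psi_{-1})$ to $(\psi_1,a_0\psi_0)$. We set
\[
L(E)=\lim_{N\to\infty}\frac1N\E\log\|A_N\|,\qquad \cZ=\{E\in\R: L(E)=0\}.
\]

On $L^2(\T)$ and on $L^2(\T;\C^2)$, let $P$ be the projection onto the Fourier modes $k\ge0$, and let $Q=I-P$. We identify functions with multiplication operators. For a scalar or matrix function $F\in C^1(\T)$,
\begin{equation}\label{eq:HS}
\|PFQ\|_{HS}^2=\sum_{k\ge1}k|\hat F(k)|^2,\qquad \|QFP\|_{HS}^2=\sum_{k\ge1}k|\hat F(-k)|^2
\end{equation}
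are finite. For real $f,g\in C^1(\T)$ we can therefore define the Fredholm determinant
\[
\Delta(f,g)=\det(I-PfQgP).
\]

\subsection{Positivity at almost every energy}

Throughout, $\om$ is an arbitrary irrational number.

\begin{thm}[First main result]\label{thm:1}
Let $f,g\in C^1(\T)$ be real with $|\Delta(f,g)|>1$. Then the Schr\"odinger operator with potential
\[
v_n=f(x_n)+g(x_{n+1})
\]
has $L(E)>0$ for Lebesgue almost every $E\in\R$. The hypothesis holds whenever $f$ is non-constant and $g=-\eps f$ with $\eps>0$.
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The sampling function on $\T^2$ is $f(x)+g(x+y)$. The hypothesis involves neither $E$ nor $\om$.
\item If $f=2\lam\cos2\pi x$ and $g=2\mu\cos2\pi(x+\phi)$, then $PfQgP$ has rank at most one and $\Delta(f,g)=1-\lam\mu\, e(-\phi)$. So for $\lam,\mu>0$ the theorem applies whenever $\cos2\pi\phi\le0$. For \eqref{eq:model} we have $\Delta=1+\eps\lam^2$.
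\end{enumerate}
\end{rmk}

\begin{thm}[Second main result]\label{thm:2}
Let $f,h\in C^1(\T)$ be real, with $h$ positive and non-constant. Then the Jacobi operator with $a_n=h(x_n)$ and $b_n=f(x_n)$ has $L(E)>0$ for Lebesgue almost every $E\in\R$.
\end{thm}

\begin{thm}[Third main result]\label{thm:3}
Let $f\in C^1(\T)$ be real with mean zero. Then the Schr\"odinger operator with potential $v_n=f(x_n)$ has $L(E)>0$ for Lebesgue almost every $E\notin[-2,2]$.
\end{thm}

These theorems have the usual spectral consequences. Let $H^+_{p,t}$ be the restriction of $H_p$ to $\ell^2(\{0,1,\dots\})$, with $b_0$ replaced by $b_0+t$.

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm:1} or \ref{thm:2}, $H_p$ has no absolutely continuous spectrum for any $p\in\T^2$. For almost every $(p,t)\in\T^2\times\R$, the operator $H_{p,t}^+$ has a basis of exponentially decaying eigenfunctions. In the setting of Theorem \ref{thm:3}, both statements hold for the part of the spectrum outside $[-2,2]$.
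\end{cor}

\begin{rmk}
The proofs use only that the numbers $\theta_n$ in \eqref{eq:xn} do not depend on $(x,y)$, and that $S$ is minimal, ergodic and commutes with translations in $x$. They apply equally to the skew-shifts
\[
(z_1,\dots,z_d)\mapsto(z_1+z_2,\dots,z_{d-1}+z_d,z_d+\om)
\]
for every $d\ge2$, with $x=z_1$ and $y=z_2$.
\end{rmk}

\subsection{The two estimates}

By a \emph{loop} we mean a $C^1$ map $M:\T\to SL(2,\C)$. Its Toeplitz operator $T(M)=PMP$ acts on $\cH_+=PL^2(\T;\C^2)$. By \eqref{eq:HS},
\[
T(M)T(M^{-1})=I-PMQM^{-1}P
\]
differs from the identity by a trace class operator. The \emph{Szeg\H{o} constant} of $M$ is
\[
\tau(M)=\det\big(T(M)T(M^{-1})\big).
\]
This is the constant in the Szeg\H{o}--Widom limit theorem \cite{Wid}. It is unchanged when $M$ is translated, or multiplied on either side by a constant matrix.

We call $M$ \emph{admissible} if $T(M)$ and $T(M^{-1})$ are invertible. Let $\Pi$ be the projection onto the constant functions, which we identify with $\C^2$.

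\begin{prop}[Lower bound]\label{prop:lower}
Let $M_1,\dots,M_N$ be admissible loops, and let
\[
G_y(x)=M_N(x+Ny)\cdots M_2(x+2y)M_1(x+y).
\]
Then
\begin{equation}\label{eq:lowerA}
\int_\T\log|\tau(G_y)|\,dy\ \ge\ \sum_{j=1}^N\log|\tau(M_j)| .
\end{equation}
Moreover, $G_y$ is admissible for almost every $y$. With the $2\times2$ matrices $m_j=\Pi T(M_j)^{-1}\Pi$,
\begin{equation}\label{eq:lowerB}
\int_\T\log\big\|\tau(G_y)\,\Pi T(G_y)^{-1}\Pi\big\|\,dy\ \ge\ \sum_{j=1}^N\log|\tau(M_j)|+\log\|m_1\cdots m_N\| .
\end{equation}
\end{prop}

\begin{prop}[Upper bound]\label{prop:upper}
Consider any family \eqref{eq:jacobi}. For Lebesgue almost every $E\in\cZ$,
\[
\sup_N\|A_N\|_2<\infty\qquad\text{and}\qquad \lim_{N\to\infty}\frac1N\|\partial_xA_N\|_2=0 .
\]
\end{prop}

The two estimates are linked by the elementary fact that $\log|\tau(G)|$ is at most a constant times $\|G\|_{L^2}\|G'\|_{L^2}$. If the one-step loop has $|\tau|>1$, Proposition \ref{prop:lower} forces this product to grow linearly in $N$, at every energy. Proposition \ref{prop:upper} forbids this at almost every energy of $\cZ$.

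\subsection{Discussion of the method}\label{ssec:disc}

Herman's argument complexifies $x$ and evaluates at $e(x)=0$. This sees only the leading Fourier coefficient of the potential, which is why it needs $\lam>1$. We complexify $y$ instead. The transfer matrices are not holomorphic in $w=e(y)$ in the unit disc, but a suitable Toeplitz determinant is. At $w=0$ different sites decouple, so the phases $\theta_n$ drop out and no Weyl sums have to be estimated. The average over $y$ is also what distinguishes the skew-shift from a rotation.

The determinant in question is a tau function in the sense of Segal and Wilson \cite{SeWi}. Its holomorphy reflects the positivity of the generator of rotations in the basic representation of a loop group \cite{PS}. Complexifying the slope of a family of lines is also a familiar step for the non-abelian Radon transform \cite{Nov}. We use none of these theories. We have not found Proposition \ref{prop:lower} in the literature.

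Proposition \ref{prop:upper} rests on Kotani theory. Studying the derivative of a cocycle through a measurable conjugacy to rotations is an idea of Avila and Krikorian \cite{AK} in the quasi-periodic case. The limit of $N^{-1}A_N^{-1}\partial_xA_N$ is an analogue of Fr\k{a}czek's degree \cite{Fra}.

Finally, we explain the role of $\eps$. For a small traceless $X$, the leading term of $\log\tau(e^X)$ is the indefinite form $\sum_{k\ge1}k\Tr\hat X(k)\hat X(-k)$. A potential $f(x_n)$ moves the transfer matrix in a fixed nilpotent direction, on which this form vanishes. In fact $\tau=1$ exactly in this case. The model of Conjecture \ref{conj} thus lies on the boundary of the region where \eqref{eq:lowerA} is effective. For it, only the last term of \eqref{eq:lowerB} remains, and this term grows linearly precisely when $|E|>2$.

\section{Proof of the lower bound (Proposition \ref{prop:lower})}

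\subsection{A determinant that is holomorphic in the disc}

Let $\cH_-=QL^2(\T;\C^2)$. Since $\alpha_j=T(M_j)$ is invertible, block elimination in $\cH_+\oplus\cH_-$ gives
\begin{equation}\label{eq:LDU}
M_j=\mat{I}{0}{\gamma_j}{I}\mat{\alpha_j}{0}{0}{\delta_j}\mat{I}{\beta_j}{0}{I},
\end{equation}
where
\[
\beta_j=\alpha_j^{-1}PM_jQ,\qquad \gamma_j=QM_jP\alpha_j^{-1},\qquad \delta_j=QM_jQ-\gamma_jPM_jQ .
\]
The operators $\beta_j$ and $\gamma_j$ are Hilbert--Schmidt.

For $|w|\le1$, let $W=W(w)$ multiply the $k$-th Fourier mode by $w^{|k|}$. Thus $W(0)=\Pi$. Define operators on $\cH_+$ and on $\cH_-$, respectively, by
\[
\Lambda_{j,i}=(W\alpha_{j+1}^{-1})\cdots(W\alpha_i^{-1})\quad(j\le i),\qquad
\Xi_{i,l}=(\delta_iW)\cdots(\delta_{l+1}W)\quad(l\le i),
\]
with empty products equal to $I$. For $1\le l\le i\le N-1$, put
\[
C_{il}=W\beta_{i+1}W\,\Xi_{i,l}\,\gamma_l:\ \cH_+\to\cH_+ .
\]
Let $\cK(w)$ be the operator on $\cH_+^N$ with blocks
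\[
\cK_{jl}=\sum_{i=\max(j,l)}^{N-1}\Lambda_{j,i}C_{il},\qquad 1\le j,l\le N,
\]
and let $\sigma(w)=\det(I+\cK(w))$.

The contraction $W$ is holomorphic for $|w|<1$, and $W$ and $W^*$ are strongly continuous for $|w|\le1$. Each $C_{il}$ contains two Hilbert--Schmidt factors. Hence, in trace norm, $\cK$ is holomorphic in the disc and continuous on its closure. So $\sigma$ has the same properties.

Since $W(0)$ vanishes on $\cH_-$, all $C_{il}$ vanish at $w=0$. Thus $\sigma(0)=1$, and Jensen's inequality yields
\begin{equation}\label{eq:jensen}
\int_\T\log|\sigma(e(y))|\,dy\ge0 .
\end{equation}

\subsection{The boundary values}

Write $M_j^y=M_j(\cdot+jy)$.

\begin{lm}\label{lm:det}
For every $y\in\T$, the operator
\[
\Sigma_y=T(M_1^y)^{-1}\cdots T(M_N^y)^{-1}\,T(G_y)
\]
differs from the identity by a trace class operator, and $\det\Sigma_y=\sigma(e(y))$.
\end{lm}

\begin{proof}
Let $w=e(y)$ and $(Du)(x)=u(x-y)$. Then $M_j^y=D^{-j}M_jD^j$, so
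\[
G_y=D^{-N}(M_ND)\cdots(M_1D).
\]
The point is that $D^{-1}=W$ on $\cH_+$, while $D=W$ on $\cH_-$.

Take $u_0\in\cH_+$ and define $u_j=M_jDu_{j-1}$, with components $u_j^\pm\in\cH_\pm$. Then
\begin{equation}\label{eq:uN}
u_N^+=D^NT(G_y)u_0 .
\end{equation}
By \eqref{eq:LDU}, the recursion is equivalent to
\[
u_{j-1}^+=W\alpha_j^{-1}u_j^+-W\beta_jWu_{j-1}^-,\qquad u_j^-=\gamma_ju_j^++\delta_jWu_{j-1}^- .
\]
As $u_0^-=0$, the second equation gives $u_i^-=\sum_{l=1}^i\Xi_{i,l}\gamma_lu_l^+$. The first then reads
\begin{equation}\label{eq:back}
u_i^+=W\alpha_{i+1}^{-1}u_{i+1}^+-\sum_{l=1}^iC_{il}u_l^+,\qquad 0\le i\le N-1 .
\end{equation}

We now argue as in the Jost--Pais identity \cite{JP}. Since $|w|=1$, the operators $\Lambda_{0,j}$ are invertible, and $\Lambda_{0,j}\Lambda_{j,i}=\Lambda_{0,i}$. Put $z_j=\Lambda_{0,j}u_j^+$ and $k_{il}=\Lambda_{0,i}C_{il}\Lambda_{0,l}^{-1}$. Multiplying \eqref{eq:back} by $\Lambda_{0,i}$ and summing over $i<j$, we get
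\[
z_j=u_0+\sum_{1\le l\le i<j}k_{il}z_l .
\]
Introduce the trace class blocks
\[
\mathcal V_{jl}=\sum_{l\le i<j}k_{il},\qquad \mathcal F_l=\sum_{l\le i<N}k_{il}.
\]
They define a strictly lower triangular operator $\mathcal V$ on $\cH_+^N$ and a row $\mathcal F:\cH_+^N\to\cH_+$. Let $\iota u=(u,\dots,u)$. Then $(z_1,\dots,z_N)=(I-\mathcal V)^{-1}\iota u_0$, and therefore
\[
z_N=\big(I+\mathcal F(I-\mathcal V)^{-1}\iota\big)u_0 .
\]
On the other hand, \eqref{eq:uN} gives $z_N=\Lambda_{0,N}D^NT(G_y)u_0=\Sigma_yu_0$, because
\[
\Lambda_{0,N}D^N=(D^{-1}\alpha_1^{-1}D)(D^{-2}\alpha_2^{-1}D^2)\cdots(D^{-N}\alpha_N^{-1}D^N).
\]
Hence $\Sigma_y=I+\mathcal F(I-\mathcal V)^{-1}\iota$.

Finally, $\Lambda_{0,j}\cK_{jl}\Lambda_{0,l}^{-1}=\mathcal F_l-\mathcal V_{jl}$. So $\cK$ is similar to $\iota\mathcal F-\mathcal V$. Using $\det(I-\mathcal V)=1$, we conclude that
\[
\sigma(w)=\det(I-\mathcal V+\iota\mathcal F)=\det\big(I+\mathcal F(I-\mathcal V)^{-1}\iota\big)=\det\Sigma_y.\qedhere
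\]
\end{proof}

\subsection{Proof of \eqref{eq:lowerA}}

Write $T_j=T(M_j^y)$ and $T_j'=T((M_j^y)^{-1})$. Define $\Sigma_y'$ by $T(G_y^{-1})=T_1'\cdots T_N'\Sigma_y'$.

After translating $x$ by $(N+1)y$, the loop $G_y^{-1}$ is a product of the same form as $G_y$. It is built from $M_N^{-1},\dots,M_1^{-1}$, with $-y$ in place of $y$. Thus Lemma \ref{lm:det} and \eqref{eq:jensen} apply to it, and
\begin{equation}\label{eq:jensen2}
\int_\T\log|\det\Sigma_y'|\,dy\ge0 .
\end{equation}
In particular $\Sigma_y$ and $\Sigma_y'$ are invertible for almost every $y$, and then $G_y$ is admissible.

If $X-I$ is trace class, then $T_jXT_j'=(T_jXT_j^{-1})(T_jT_j')$ has determinant $\tau(M_j)\det X$. We apply this $N$ times to
\[
T(G_y)T(G_y^{-1})=T_N\cdots T_1\,\Sigma_y\,T_1'\cdots T_N'\,\Sigma_y'
\]
and obtain
\begin{equation}\label{eq:factor}
\tau(G_y)=\sigma(e(y))\,\det\Sigma_y'\,\prod_{j=1}^N\tau(M_j).
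\end{equation}
Now \eqref{eq:lowerA} follows from \eqref{eq:jensen} and \eqref{eq:jensen2}.

\subsection{Proof of \eqref{eq:lowerB}}

Let $w=e(y)$ with $\sigma(w)\ne0$, and let $\xi\in\C^2$. In the proof of Lemma \ref{lm:det}, choose $u_0=T(G_y)^{-1}\xi$. Then $u_N^+=\xi$ by \eqref{eq:uN}. Iterating \eqref{eq:back} gives
\[
u_j^+=\Lambda_{j,N}\xi-\sum_{i=j}^{N-1}\sum_{l=1}^i\Lambda_{j,i}C_{il}u_l^+,\qquad 0\le j\le N .
\]
The equations with $j\ge1$ say that $(I+\cK)(u_j^+)_{j=1}^N=(\Lambda_{j,N}\xi)_{j=1}^N$. Inserting this into the equation with $j=0$, we find $\sigma(w)\Pi T(G_y)^{-1}\xi=Y(w)\xi$, where
\[
Y(w)\xi=\sigma\,\Pi\Lambda_{0,N}\xi-\sum_{1\le l\le i<N}\Pi\Lambda_{0,i}C_{il}\Big[\sigma\,(I+\cK)^{-1}(\Lambda_{j,N}\xi)_{j=1}^N\Big]_l .
\]
The map $K\mapsto\det(I+K)(I+K)^{-1}$ extends to an entire function from the trace class to the bounded operators \cite[Chapter 5]{Sim2}. So the $2\times2$ matrix $Y(w)$ is holomorphic in the disc and continuous on its closure.

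At $w=0$ the $C_{il}$ vanish and $W=\Pi$, so $Y(0)=m_1\cdots m_N$. Since $\log\|Y\|$ is subharmonic,
\[
\int_\T\log\big\|\sigma(e(y))\,\Pi T(G_y)^{-1}\Pi\big\|\,dy\ge\log\|m_1\cdots m_N\| .
\]
Together with \eqref{eq:jensen2} and \eqref{eq:factor}, this proves \eqref{eq:lowerB}. \qed

\section{Proof of the upper bound (Proposition \ref{prop:upper})}

\subsection{Preliminaries}

Let $\mathcal G_{nm}(z,p)=\langle\delta_n,(H_p-z)^{-1}\delta_m\rangle$ for $\Im z>0$. For each $p$, these functions have finite boundary values $\mathcal G_{nm}(E+i0,p)$ at almost every $E$, and those of $\mathcal G_{nn}$ are non-zero almost everywhere. We use two classical theorems.

\begin{thm}[Kotani \cite{Kot,Sim1,Min}; see also \cite{Tes,Rem}]\label{thm:kotani}
For almost every $p$, we have $\Re\mathcal G_{00}(E+i0,p)=0$ for almost every $E\in\cZ$.
\end{thm}

\begin{thm}[Plessner; see {\cite[Chapter 6]{Pom}}]\label{thm:plessner}
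Let $F$ be holomorphic in the upper half-plane. At almost every $E\in\R$, either $F$ has a finite non-tangential limit, or $F$ maps every truncated Stolz angle with vertex $E$ onto a dense subset of $\C$.
\end{thm}

The first step gives all moments of the Green's function.

\begin{lm}\label{lm:moments}
For almost every $E\in\cZ$ and every $q<\infty$,
\[
\sup_{0<\eta<1}\E|\mathcal G_{00}(E+i\eta,\cdot)|^q<\infty .
\]
\end{lm}

\begin{proof}
It suffices to treat positive integers $q$. Let $\nu(z)$ be the harmonic measure of $\R\setminus\cZ$ seen from $z$ in the upper half-plane.

The function $\arg(\mathcal G_{00}/i)$ is harmonic and bounded by $\pi/2$ in absolute value. By Theorem \ref{thm:kotani}, for almost every $p$ its boundary values vanish almost everywhere on $\cZ$. For such $p$ and all $z$,
\[
\big|\arg\big(\mathcal G_{00}(z,p)/i\big)\big|\le\tfrac\pi2\,\nu(z).
\]
Consider the holomorphic function $F(z)=\E\big[(\mathcal G_{00}(z,\cdot)/i)^q\big]$. Wherever $\nu(z)\le 2/(3q)$, the argument of the integrand lies in $[-\pi/3,\pi/3]$, so
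\begin{equation}\label{eq:sector}
\Re F(z)\ge\tfrac12\,\E|\mathcal G_{00}(z,\cdot)|^q .
\end{equation}
At almost every $E\in\cZ$, the function $\nu$ has non-tangential limit $0$. Then $F$ maps a small Stolz angle at $E$ into the right half-plane. By Theorem \ref{thm:plessner}, $F$ has a finite non-tangential limit at almost every $E\in\cZ$. The lemma now follows from \eqref{eq:sector}.
\end{proof}

\subsection{The invariant quadratic form}

From now on $E$ is a fixed typical point of $\cZ$. By Fubini's theorem we may assume that, for almost every $p$, all boundary values at $E$ are finite and all $\mathcal G_{nn}(E+i0,p)$ are purely imaginary and non-zero. Put $\rho_{nm}=\Im\mathcal G_{nm}(E+i0,p)$ and
\[
R(p)=\mat{\rho_{00}}{a_{-1}\rho_{0,-1}}{a_{-1}\rho_{0,-1}}{a_{-1}^2\rho_{-1,-1}} .
\]
The symmetric array $\rho_{nm}$ solves $H_p\rho=E\rho$ in each index. Hence
\begin{equation}\label{eq:inv}
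R(Sp)=A(p)R(p)A(p)^T .
\end{equation}

The matrix $R$ is positive definite. To see this, let $u=a_{-1}\mathcal G_{0,-1}$. Writing $\mathcal G$ in terms of the two Weyl solutions gives $a_{-1}^2\mathcal G_{00}\mathcal G_{-1,-1}=u(u-1)$. At $E+i0$ this becomes $(u-\frac12)^2=\frac14-R_{11}R_{22}$. So either $u$ is real and $\det R=R_{11}R_{22}>0$, or $\Re u=\frac12$ and $\det R=\frac14$. By \eqref{eq:inv} and ergodicity, $\det R$ is a positive constant.

The matrices $(\Im\mathcal G_{nm}(E+i\eta,p))_{n,m}$ are positive semi-definite, so their entries are controlled by the diagonal ones. By Lemma \ref{lm:moments}, each entry is bounded in every $L^q$ as $\eta\to0$. Therefore
\begin{equation}\label{eq:Lq}
\Im\mathcal G_{nm}(E+i\eta,\cdot)\to\rho_{nm}\quad\text{in }L^q(\T^2)\text{ for all }q<\infty .
\end{equation}

Let $B(p)\in SL(2,\R)$ be the positive square root of $R/\sqrt{\det R}$. Then $B$ and $B^{-1}$ lie in every $L^q$. By \eqref{eq:inv},
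\[
O_N(p)=B(S^Np)^{-1}A_N(p)B(p)\in SO(2).
\]
H\"older's inequality gives
\begin{equation}\label{eq:bounded}
\sup_N\|A_N\|_q<\infty\qquad\text{for all }q<\infty .
\end{equation}
This contains the first claim of the proposition.

Next let $\Theta=A^{-1}\partial_xA$ and $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\begin{lm}\label{lm:drift}
We have $\E\Tr(J\Theta R)=0$.
\end{lm}

\begin{proof}
Primes denote $\partial_x$. Since $S$ commutes with translations in $x$, the operator $H_p'$ is the Jacobi matrix with coefficients $a'(S^np)$ and $b'(S^np)$. The functional $X\mapsto\E\langle\delta_0,X_p\delta_0\rangle$ is a trace on covariant band matrices. Hence, for all $k\ge0$,
\[
(k+1)\,\E\langle\delta_0,H'H^k\delta_0\rangle=\E\,\partial_x\langle\delta_0,H^{k+1}\delta_0\rangle=0 .
\]
By the Neumann series and analytic continuation, $\E\langle\delta_0,H'(H-z)^{-1}\delta_0\rangle=0$ for $\Im z>0$. By covariance this says that $\E[b'\mathcal G_{00}+2a'\mathcal G_{01}]=0$. Taking imaginary parts and using \eqref{eq:Lq}, we get
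\[
\E[b'\rho_{00}+2a'\rho_{01}]=0.
\]
A direct computation gives
\[
J\Theta=\mat{-b'-2(E-b)a'/a}{a'/a}{a'/a}{0}.
\]
Since $(E-b)\rho_{00}-a_{-1}\rho_{0,-1}=a\rho_{01}$, we find $\Tr(J\Theta R)=-(b'\rho_{00}+2a'\rho_{01})$.
\end{proof}

\subsection{Sublinear growth of the derivative}

Let $\Theta_N=A_N^{-1}\partial_xA_N$. By the product rule, $\Theta_N=\sum_{n<N}A_n^{-1}(\Theta\circ S^n)A_n$. Thus
\[
B^{-1}\Theta_NB=\sum_{n=0}^{N-1}\mathcal U^n\Phi,\qquad \Phi=B^{-1}\Theta B,\qquad \mathcal U\Psi=O_1^{-1}(\Psi\circ S)O_1 .
\]
The operator $\mathcal U$ is an isometry of each space $L^q$ of matrix functions, and $\Phi$ lies in all of them.

By the mean ergodic theorem, $N^{-1}B^{-1}\Theta_NB$ converges in $L^2$ to a limit $\Phi_\infty$. These averages are bounded in every $L^q$, so they converge in every $L^q$. Consequently
\[
N^{-1}\Theta_N\to\Theta_\infty:=B\Phi_\infty B^{-1}\quad\text{in every }L^q .
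\]
We have $\partial_xA_N=A_N\Theta_N$. In view of \eqref{eq:bounded}, it remains to show that $\Phi_\infty=0$.

\medskip
\emph{The antisymmetric part.} Rotations commute with $J$, so $\Tr(J\,\mathcal U\Psi)=\Tr(J\Psi)\circ S$. By ergodicity, $\Tr(J\Phi_\infty)=\E\Tr(J\Phi)$. Since $B$ is symmetric with determinant one, $BJB^{-1}=B^2J$. Hence
\[
\Tr(J\Phi)=\Tr(J\Theta B^2)=(\det R)^{-1/2}\Tr(J\Theta R).
\]
Lemma \ref{lm:drift} gives $\Tr(J\Phi_\infty)=0$. This means that $\Phi_\infty$ is symmetric.

\medskip
\emph{The symmetric part.} Let $Z=B^{-2}$. By \eqref{eq:inv}, $A_N^T(Z\circ S^N)A_N=Z$ for all $N$. Given $\kappa>0$, choose a smooth matrix function $\tilde Z$ with $\|\tilde Z-Z\|_4\le\kappa$, and set
\[
Z_N=A_N^T(\tilde Z\circ S^N)A_N .
\]
By \eqref{eq:bounded}, $\|Z_N-Z\|_2\le C\kappa$, with $C$ independent of $N$ and $\kappa$. The function $Z_N$ is $C^1$, and
\[
\partial_xZ_N=\Theta_N^TZ_N+Z_N\Theta_N+A_N^T\big((\partial_x\tilde Z)\circ S^N\big)A_N .
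\]
Pair this identity with a smooth matrix function $\Psi$. After an integration by parts in $x$, the left side is bounded uniformly in $N$. So is the last term, by \eqref{eq:bounded}. Dividing by $N$ and letting $N\to\infty$, we obtain
\[
\big|\E\Tr\big(\Psi(\Theta_\infty^TZ+Z\Theta_\infty)\big)\big|\le 2C\kappa\,\|\Psi\|_\infty\|\Theta_\infty\|_2 .
\]
Since $\kappa$ and $\Psi$ are arbitrary, $\Theta_\infty^TZ+Z\Theta_\infty=0$. Multiplying by $B$ on both sides gives $\Phi_\infty^T+\Phi_\infty=0$.

\medskip
Thus $\Phi_\infty$ is both symmetric and antisymmetric, so it vanishes. This proves Proposition \ref{prop:upper}. \qed

\section{Proof of the main results}

\subsection{Combining the two estimates}

\begin{lm}\label{lm:tau}
Let $G$ be a loop and let $\ell(G)=\frac1{4\pi}\|G\|_{L^2(\T)}\|G'\|_{L^2(\T)}$. Then $|\tau(G)|\le e^{\ell(G)}$. If $G$ is admissible, then also
\[
\big\|\tau(G)\,\Pi T(G)^{-1}\Pi\big\|\le\|G\|_{L^2(\T)}\,e^{\ell(G)} .
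\]
\end{lm}

\begin{proof}
Let $\Gamma=PGQG^{-1}P$. Up to signs and order, $G^{-1}$ has the same entries as $G$. So \eqref{eq:HS} and Cauchy--Schwarz give
\[
\|\Gamma\|_{tr}\le\|PGQ\|_{HS}\|QG^{-1}P\|_{HS}\le\frac12\sum_k|k||\hat G(k)|^2\le\ell(G).
\]
Both $|\det(I-\Gamma)|$ and $\|\det(I-\Gamma)(I-\Gamma)^{-1}\|$ are at most $\exp\|\Gamma\|_{tr}$; see \cite[Theorem V.5.1]{GK}. The first bound follows. For the second, use
\[
T(G)^{-1}=T(G^{-1})(I-\Gamma)^{-1},\qquad \|\Pi T(G^{-1})\|\le\|G\|_{L^2(\T)}.\qedhere
\]
\end{proof}

\begin{lm}\label{lm:criterion}
Suppose that for every $E\in\R$ there are an admissible loop $M=M_E$ and a loop $C$ with
\begin{equation}\label{eq:conj}
A(x,y)=C(x+y)\,M(x)\,C(x)^{-1}.
\end{equation}
Let $r$ be the spectral radius of the matrix $m=\Pi T(M)^{-1}\Pi$. Then, for almost every $E\in\cZ$,
\[
|\tau(M)|\le1\qquad\text{and}\qquad r\,|\tau(M)|\le1 .
\]
\end{lm}

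\begin{proof}
Take $E\in\cZ$ for which the conclusion of Proposition \ref{prop:upper} holds, and let
\[
\tilde A_N(x,y)=M(x_{N-1})\cdots M(x_0)=C(x_N)^{-1}A_N(x,y)C(x).
\]
Since $\partial_xx_N=1$, we have $\|\tilde A_N\|_2=O(1)$ and $\|\partial_x\tilde A_N\|_2=o(N)$.

Apply Proposition \ref{prop:lower} to $M_j=M(\cdot+\theta_{j-1})$. These loops are admissible, with $\tau(M_j)=\tau(M)$ and $m_j=m$. By \eqref{eq:xn}, $G_y(x)=\tilde A_N(x+y,y)$. Cauchy--Schwarz and Jensen's inequality give
\[
\int_\T\ell(G_y)\,dy\le\frac1{4\pi}\|\tilde A_N\|_2\|\partial_x\tilde A_N\|_2=o(N),\qquad \int_\T\log\|G_y\|_{L^2(\T)}\,dy=O(1).
\]
Lemma \ref{lm:tau}, \eqref{eq:lowerA} and \eqref{eq:lowerB} now yield
\[
N\log|\tau(M)|\le o(N),\qquad N\log|\tau(M)|+\log\|m^N\|\le o(N).
\]
Since $\|m^N\|\ge r^N$, the lemma follows.
\end{proof}

In the computations below we write $T_f=PfP$ for scalar $f$, and
\[
F(s)=\mat{s}{-1}{1}{0},\qquad U(t)=\mat1t01,\qquad V(t)=\mat10t1 .
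\]
We also allow $t$ to be an operator. Note that $U(t)F(s)=F(s+t)$ and $F(s)V(t)=F(s-t)$.

\subsection{Proof of Theorem \ref{thm:1}}

Here
\[
A(x,y)=F\big(E-f(x)-g(x+y)\big)=U(-g(x+y))\,F(E)\,V(f(x)).
\]
So \eqref{eq:conj} holds with
\[
C=U(-g),\qquad M=F(E)K,\qquad K=V(f)U(-g)=\mat{1}{-g}{f}{1-fg}.
\]
Let $\Gamma=T_{fg}-T_fT_g=PfQgP$. As $f$ and $g$ are real, $\Gamma^*=T_{fg}-T_gT_f$. Multiplying out shows that
\[
T(K)=V(T_f)\mat I00{I-\Gamma}U(-T_g),\qquad
T(K^{-1})=U(T_g)\mat{I-\Gamma^*}00IV(-T_f).
\]
Since $\det(I-\Gamma)=\Delta(f,g)\ne0$, the loops $K$ and $M$ are admissible, and
\begin{equation}\label{eq:tauM}
\tau(M)=\tau(K)=|\Delta(f,g)|^2 .
\end{equation}
This exceeds $1$ for every $E$. By Lemma \ref{lm:criterion}, $\cZ$ has measure zero.

If $g=-\eps f$, then $-\Gamma=\eps(QfP)^*(QfP)\ge0$. By \eqref{eq:HS},
\[
\Delta(f,-\eps f)\ge1+\eps\sum_{k\ge1}k|\hat f(k)|^2,
\]
which exceeds $1$ when $f$ is non-constant. \qed

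\subsection{Proof of Theorem \ref{thm:2}}

Now \eqref{eq:conj} holds with $C=I$ and
\[
M=KF(E),\qquad K=\mat{1/h}{-f/h}{0}{h}.
\]
The operators $T(K)$ and $T(K^{-1})$ are block upper triangular. Their diagonal entries $T_h$ and $T_{1/h}$ are positive and invertible, so $M$ is admissible. By the scalar case of Widom's formula \cite{Wid},
\[
\det(T_hT_{1/h})=\det(T_{1/h}T_h)=\exp\sum_{k\ge1}k\,\big|\widehat{\log h}(k)\big|^2 .
\]
The constant $\tau(M)$ is the product of these two determinants. It exceeds $1$ because $h$ is non-constant. By Lemma \ref{lm:criterion}, $\cZ$ has measure zero. \qed

\subsection{Proof of Theorem \ref{thm:3}}

Take $g=0$ in the proof of Theorem \ref{thm:1}. Then $M=F(E)V(f)$ is admissible, and $\tau(M)=1$ by \eqref{eq:tauM}. Moreover $T(M)^{-1}=V(-T_f)F(E)^{-1}$. Since $f$ has mean zero, $m=F(E)^{-1}$. For $|E|>2$ this matrix has spectral radius $r>1$. By Lemma \ref{lm:criterion}, $\cZ\setminus[-2,2]$ has measure zero. \qed

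\subsection{Proof of Corollary \ref{cor}}

Let $I=\R$ in the first two settings and $I=\R\setminus[-2,2]$ in the third. Then $L>0$ almost everywhere on $I$. By the Ishii--Pastur theorem, $H_p$ has no absolutely continuous spectrum in $I$ for almost every $p$. Since $S$ is minimal, the absolutely continuous spectrum does not depend on $p$ \cite{LS,Rem}. This proves the first claim.

The second claim follows by the standard spectral averaging argument \cite{SiWo}. By the theorems of Oseledets and Fubini, for almost every $p$ there is a null set $\mathcal N_p\subset I$ with the following property. For $E\in I\setminus\mathcal N_p$, every non-zero solution of $H_p\psi=E\psi$ either grows or decays exponentially at $+\infty$.

Let $\mu_t$ be the spectral measure of $H^+_{p,t}$ for the cyclic vector $\delta_0$. The average $\int\mu_t\,dt$ is Lebesgue measure, so $\mu_t(\mathcal N_p)=0$ for almost every $t$. For $\mu_t$-almost every $E$, the solution satisfying the boundary condition is polynomially bounded. If such an $E$ lies in $I\setminus\mathcal N_p$, this solution must decay exponentially. Hence the restriction of $\mu_t$ to $I$ is pure point, with exponentially decaying eigenfunctions. \qed

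\end{document}
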